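\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ex}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\wt}{wt}
\title{A linear lower bound for distinct dot products in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that $N$ points in $\R^2$ determine at least $cN$ distinct dot
products, where $c>0$ is absolute. This is optimal up to the constant and
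settles the dot-product conjecture with no logarithmic loss. The bound
holds in characteristic zero for every nondegenerate bilinear form that
does not vanish identically on the point set, and it gives the sharp
estimates $|AA\pm AA|\gg|A|^2$. The proof has an arithmetic part and a
spectral part. The first shows that differences of slopes remain almost
distinct modulo any multiplicative group of small rank. The second shows
that few dot products force the ratios of proportional points into such
groups.
\end{abstract}
\maketitle

\section{Introduction}

Let $P\subset\R^2$ consist of $N$ points, and write
$\Lambda(P)=\{p\cdot q:p,q\in P\}$. A square integer grid, a regular
polygon centered at the origin, and a geometric progression on a ray all
have $|\Lambda(P)|=O(N)$. The dot-product conjecture says that these
examples are essentially extremal. Iosevich, Roche-Newton, and Rudnev
\cite[Conjecture 1]{IRR} state it for bilinear forms, up to logarithmic
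factors, and remark that they have no evidence that such factors are
needed. They also explain why the method of Guth and Katz \cite{GK} does
not apply.

The Szemer\'edi--Trotter theorem yields the exponent $2/3$. Hanson,
Roche-Newton, and Senger \cite{HRS} were the first to exceed it for dot
products. Kokkinos \cite{Kok} obtained $2/3+7/1425$, and Lu \cite{Lu1}
obtained $2/3+7/885$. Very recently Lu \cite{Lu2} reached $3/4$ by an
arithmetic method, and noted that this can be exceeded slightly. We prove
the linear bound.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $k$
be a field of characteristic zero, let $\Phi$ be a nondegenerate bilinear
form on $k^2$, and let $P\subset k^2$ be finite. If $\Phi$ does not vanish
identically on $P\times P$, then
\[
 |\{\Phi(p,q):p,q\in P\}|\ge c|P|.
\]
In particular, $|\Lambda(P)|\ge c|P|$ for every finite $P\subset\R^2$.
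\end{theorem}

The theorem has no pinned analogue, since Lu \cite[Section 6]{Lu1}
constructed sets with $\max_{p\in P}|p\cdot P|=o(N)$. Taking $P=A\times B$
and $\Phi(p,q)=p_1q_2\pm p_2q_1$ gives the following.

\begin{corollary}\label{cor:sp}
If $A,B\subset\C\setminus\{0\}$ are finite sets with at least two elements
each, then $|AB+AB|\gg|A||B|$ and $|AB-AB|\gg|A||B|$.
\end{corollary}

Initial segments of the positive integers show that this is sharp. For
$|AA+AA|$ with $A$ real, the exponents $19/12$ and $127/80$ were obtained
in \cite{IRR} and \cite{RS}.

The proof of Theorem \ref{thm:main} treats separately the directions of
the points and their positions along lines through the origin.

\smallskip\noindent\textbf{The directions.}\enspace
Theorem \ref{thm:arith} implies that the differences of $D\ge2$ algebraic
numbers meet at least $D/(r+2)^{O(1)}$ cosets of any multiplicative group
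of rank $r$. The loss is independent of $D$, of the heights, and of the
number field. The theorem also applies to dense graphs, and it provides
one subgraph that works for all groups of small rank at once.

Its framework comes from earlier work. The product formula was combined
with random dyadic grids at the infinite places in OpenAI's weak pinned
distance theorem \cite{OAI} and in \cite{Lu2}. The latter paper adapts a
recent machine-found argument for the Erd\H{o}s--Tur\'an problem. It
proves the closest predecessor of Theorem \ref{thm:arith}, namely that the
cosines determined by $D$ directions have rank $\gg\sqrt D$, and it
exploits the rank through Auerbach's lemma, as we do. The discrepancy
argument in Step 5 of our proof is akin to the variance estimate of
\cite{OAI}.

\smallskip\noindent\textbf{The radial positions.}\enspace
If $p=\lambda\tilde p$, then $\Phi(p,q)=\lambda\Phi(\tilde p,q)$ for every
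$q$. We use this to bound the rank of the ratios $\lambda$ by the singular
values of the matrix recording which points produce which values (Lemma
\ref{lem:rank}). A small-set expansion argument then finds a part of the
configuration on which this rank is small enough for Theorem
\ref{thm:arith}. All losses are measured in terms of the sizes of the
projection fibers, and never in terms of $N$. This is why no logarithm
survives.

Section \ref{sec:tools} collects three lemmas, and Section
\ref{sec:arith} proves the arithmetic theorem. Sections \ref{sec:radial}
and \ref{sec:fibers} treat sets whose occupied lines carry comparable
numbers of points. Section \ref{sec:proof} removes that assumption.

We write $X\ll Y$, $Y\gg X$, or $X=O(Y)$ for $|X|\le CY$. Constants are
absolute unless stated otherwise. Rank means torsion-free rank.

\section{Cells, correlated vectors, and expanders}\label{sec:tools}

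Until Section \ref{sec:proof}, $k$ is a number field. For a place $w$ of
$k$, let $|\cdot|_w$ extend the standard absolute value on $\Q_w$, and put
$n_w=[k_w:\Q_w]/[k:\Q]$. The weights of the infinite places sum to $1$,
and the product formula states that $\sum_wn_w\log|\gamma|_w=0$ for
$\gamma\in k^\times$. Put
\[
 \|\gamma\|=\sum_wn_w\bigl|\log|\gamma|_w\bigr|.
\]

Fix a finite set $X\subset k$. For each $w$ we define a measure space
$\Omega_w$ of mass $n_w$ and ultrametrics $d_\omega$ on $X$, indexed by
$\omega\in\Omega_w$. If $w$ is finite, $\Omega_w$ is a point and
$d_\omega(x,y)=|x-y|_w$. If $w$ is infinite, embed $X$ in $\C$
accordingly. Take nested square grids of sides $2^{i+\zeta}$,
$i\in\mathbb Z$, where $\zeta\in[0,1)$, the common orientation, and the
shift of each grid are uniformly random. Let $\Omega_w$ be this
probability space rescaled to mass $n_w$. For $x\ne y$, let $d_\omega(x,y)$
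be the side of the smallest grid square containing both points.

The law of the grids is invariant under translations, rotations, and
dilations. Hence the law of $\log d_\omega(x,y)-\log|x-y|_w$ is the same
for all pairs $x\ne y$ and all infinite $w$. It has finite variance: it is
at least $-\log\sqrt2$, and a grid of side $s$ separates $x$ from $y$ with
probability at most $\sqrt2|x-y|_w/s$.

Let $\Omega$ be the disjoint union of the $\Omega_w$. A \emph{cell over
$\omega$} is a pair $(s,B)$, where $s\in\R$ and $B\subseteq X$ is a class
of the equivalence relation $d_\omega\le e^s$. We denote it simply by $B$.
Lebesgue measure in $s$ and counting measure in $B$ give a measure
$m_\omega$ on these cells. Put $m=\int_\Omega m_\omega\,d\omega$.

\begin{lemma}[Cross-ratios and cells]\label{lem:cells}
Let $u,u',v,v'\in X$ be distinct. Call a cell \emph{crossing} if it
separates $\{u,v\}$ from $\{u',v'\}$, or $\{u,v'\}$ from $\{u',v\}$. Put
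\begin{equation}\label{eq:gamma}
 \gamma=\frac{(u-v')(u'-v)}{(u-v)(u'-v')},\qquad
 \ell(\omega)=\int(1_B(u)-1_B(u'))(1_B(v)-1_B(v'))\,dm_\omega.
\end{equation}
\begin{enumerate}
\item[(a)] On $\Omega_w$ we have $\ell=\log|\gamma|_w+\xi$. Here $\xi=0$
if $w$ is finite, and $\xi$ has mean zero and variance $O(1)$ if $w$ is
infinite.
\item[(b)] Only crossing cells contribute to $\ell(\omega)$, and their
$m_\omega$-measure is $|\ell(\omega)|$.
\item[(c)] $\int(1_B(u)-1_B(v))(1_B(u')-1_B(v'))\,dm=0$, and this
integrand is negative only on crossing cells.
\end{enumerate}
\end{lemma}
\begin{proof}
At level $s$, the sum $\sum_B1_B(x)1_B(y)$ is the indicator of
$s\ge\log d_\omega(x,y)$. Therefore
\[
 \ell(\omega)=\log\frac{d_\omega(u,v')\,d_\omega(u',v)}
                        {d_\omega(u,v)\,d_\omega(u',v')},
\]
which gives (a). The integrand in \eqref{eq:gamma} is $1$ on the first
type of crossing cell, $-1$ on the second, and $0$ elsewhere. Cells over
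$\omega$ are nested or disjoint, so at most one type occurs. This gives
(b). The identity in (c) follows from (a), with $u'$ and $v$ exchanged,
and the product formula. Its integrand is negative only when $B$ separates
$\{u,v'\}$ from $\{u',v\}$.
\end{proof}

The next lemma uses the tensor positivity behind the classical bounds of
Welch and Sidelnikov.

\begin{lemma}[A correlated pair]\label{lem:pair}
There are absolute $c,C>0$ such that the following holds. Let $j\ge1$ be
an integer, and let $R$ be a positive semidefinite operator of finite rank
on a real Hilbert space, with $\|R\|\le1$ and $\tr R^2\le j$. Suppose that
$x_1,\dots,x_n$ satisfy $\|x_i\|^2\le W$ and
$\langle Rx_i,x_i\rangle\ge\theta>0$. If $n\ge(CW/\theta)^{2j+1}$, then
$\langle x_i,x_{i'}\rangle\ge c\theta$ for some $i\ne i'$.
\end{lemma}
\begin{proof}
Let $x,x'$ be independent uniform members of the list, and put
$Z=\langle x,x'\rangle$. Let $g,g'$ be independent centered Gaussian
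vectors with covariance $R$. Then
$\Ex\langle g,x\rangle^{2j}\ge(2j-1)!!\,\theta^j\ge(j\theta/e)^j$.
If $r_l$ are the eigenvalues of $R$, then
\[
 \Ex\cosh(\langle g,g'\rangle/2)=\prod_l(1-r_l^2/4)^{-1/2}\le e^j,
\]
so $\Ex\langle g,g'\rangle^{2j}\le(4e)^j(2j)!$. Cauchy--Schwarz for the
tensors $\Ex g^{\otimes2j}$ and $\Ex x^{\otimes2j}$ now gives
$\Ex Z^{2j}\ge(c'\theta)^{2j}$ with $c'>0$ absolute. Since
$\Ex Z^{2j+1}=\|\Ex x^{\otimes(2j+1)}\|^2\ge0$,
\[
 2\,\Ex\max(Z,0)^{2j+1}\ge\Ex|Z|^{2j+1}\ge(c'\theta)^{2j+1}.
\]
Equal indices contribute at most $2W^{2j+1}/n$ to the left side. For large
$C$ this is less than half the right side.
\end{proof}

Finally we record a standard expander decomposition. Consider a weighted
graph on a finite set $T$, with weighted degrees at most $\Delta$. Suppose
that $T$ is partitioned into parts of size at most $b$, with no edges
between parts. Let $0<a\le b$ and $\eps>0$, and put
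$\varphi=\eps/\log_2(2b/a)$. Call a part \emph{large} if it has at least
$a$ vertices. A \emph{splitting step} takes a large part $Z$ and a set
$S\subset Z$ with $|S|\le|Z|/2$ whose edges to $Z\setminus S$ have weight
less than $\varphi\Delta|S|$. It deletes these edges and replaces $Z$ by
$S$ and $Z\setminus S$.

\begin{lemma}[Splitting]\label{lem:split}
Any sequence of splitting steps deletes weight at most $\eps\Delta|T|$,
even if other edges are removed between steps. If no step is possible,
then for every large part $Z$ and every function $f$ on $Z$, with mean
$f_Z$,
\begin{equation}\label{eq:cheeger}
 \Delta\sum_{x\in Z}|f(x)-f_Z|^2
 \le2\varphi^{-2}\sum_{\{x,y\}\subset Z}w_{xy}|f(x)-f(y)|^2,
\end{equation}
where $w_{xy}$ are the remaining weights.
\end{lemma}
\begin{proof}
Charge $\varphi\Delta$ to each vertex of $S$. The part containing a vertex
is at least halved whenever that vertex is charged, so this happens at
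most $\log_2(2b/a)$ times. At the end, a large part has isoperimetric
constant at least $\varphi\Delta$. By the discrete Cheeger inequality, its
Laplacian has spectral gap at least $(\varphi\Delta)^2/(2\Delta)$.
\end{proof}

\section{Differences modulo a group of small rank}\label{sec:arith}

Let $U,V\subset k$ have $D$ elements each. We regard them as the two
disjoint sides of a bipartite graph $E\subseteq\{(u,v)\in U\times V:u\ne
v\}$. A \emph{coloring of rank at most $M$} gives the edge $(u,v)$ the
color $a_ub_v(u-v)\Gamma$, where $a_u,b_v\in k^\times$ are arbitrary and
$\Gamma\le k^\times$ has rank at most $M$. A \emph{fiber} of a subgraph is
a maximal nonempty set of its edges having the same color and the same
endpoint in $V$.

\begin{theorem}\label{thm:arith}
There is an absolute $C_0$ such that the following holds. Let
$0<\rho\le1/2$, $M\ge\rho^{-C_0}$, $Y=M^{\rho^{-C_0}}$, and
$|E|\ge\rho D^2$.
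\begin{enumerate}
\item[(i)] In every coloring of rank at most $M$, the graph $E$ has at
least $D^2/Y$ fibers.
\item[(ii)] After possibly exchanging $U$ and $V$, there is
$E_0\subseteq E$ with $|E_0|\ge D^2/Y$, whose nonzero degrees on $U$ are
$\gg\rho^4D$, and which has the following property. If $E'\subseteq E_0$
is nonempty and its nonzero degrees on $U$ are at least $D/M$, then in
every coloring of rank at most $M$ some fiber of $E'$ has at most $Y$
edges.
\end{enumerate}
\end{theorem}

\begin{proof}
We take $C_0$ large, so that $M$ exceeds every quantity $\rho^{-O(1)}$
below and $Y$ exceeds every quantity $M^{\rho^{-O(1)}}$ below. A fiber has
at most $D$ edges. So if $D\le\rho Y$, both statements hold, with $E_0$
the edges at those $u$ of degree at least $\rho D/2$. Assume $D>\rho Y$.

\smallskip\noindent\emph{Step 1: vectors attached to the vertices.}
Apply Lemma \ref{lem:split} to $E$ with $\Delta=D$, $b=2D$, $a=\rho D/4$,
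and parameter $\rho/8$. At most $\rho D^2/2$ edges are deleted or lie in
parts that are not large. Hence there is a large part $X$. Let $\nu$ be
the uniform probability measure on $X$. Let $E_1$ be the graph on $X$, and
write $\int_{E_1}$ for integration against $\nu\times\nu$ over ordered
adjacent pairs. By \eqref{eq:cheeger}, for some $Q\ll\rho^{-3}$,
\begin{equation}\label{eq:poincare}
 \operatorname{Var}_\nu f\le Q\int_{E_1}|f(x)-f(y)|^2
 \qquad\text{for all }f.
\end{equation}
Testing on the indicator of a vertex shows that every neighborhood has
measure at least $1/(4Q)$.

Form the cells of the image of $X$ in $k$. Put $\beta_1=M^{-10}$ and
$\beta_2=\beta_1^{100}$. For $i=1,2$, call a cell \emph{$i$-balanced} if
$\beta_i\le\nu(B)\le1-\beta_i$. Each element of $k$ has $\nu$-measure at
most $2/|X|<\beta_2$. Thus a balanced cell is neither a single point nor
the whole set, and the balanced cells have finite measure. Put
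\[
 W_i=1+m\{i\text{-balanced cells}\},\qquad
 \eps=\max(\beta_1^{20}W_1,\ \beta_2^{20}W_2).
\]
Define $\phi_i(x)\in L^2(m)$ to be $1_B(x)-\nu(B)$ on $i$-balanced cells
and $0$ on the others. Then $\|\phi_i(x)\|^2\le W_i$. Write
\[
 \phi=\phi_2,\qquad \Sigma=\Ex_\nu\,\phi\otimes\phi,\qquad
 \sigma^2=\tr\Sigma^2=\Ex_{x,y}\langle\phi(x),\phi(y)\rangle^2.
\]
None of these objects depends on a coloring.

\smallskip\noindent\emph{Step 2: rectangles.}
Fix $\Gamma$ of rank at most $M$. The functions $w\mapsto\log|\gamma|_w$,
$\gamma\in\Gamma$, span a subspace of dimension at most $M$ in the
$\ell^1$ space with weights $n_w$. By Auerbach's lemma and Hahn--Banach,
this subspace has a basis of unit vectors $e_l$ whose coordinate
functionals are given by functions $s_l$ of $w$ with $|s_l|\le1$. Regard
these as functions on $\Omega$ and on cells. For $\gamma\in\Gamma$,
\begin{equation}\label{eq:auerbach}
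 \bigl|\log|\gamma|_w\bigr|\le\|\gamma\|\sum_l|e_l(w)|,\qquad
 \|\gamma\|\le\sum_l\Bigl|\sum_wn_ws_l(w)\log|\gamma|_w\Bigr|.
\end{equation}
Let $\lambda$ be the measure on $\Omega$ with density
$\sum_l|e_l|+1_{w\mid\infty}$. Its mass is at most $M+1$.

If a cell is not $i$-balanced, then either it or its complement has
measure less than $\beta_i$; call that set its light side. Two points are
\emph{$i$-close at $\omega$} if they lie on the light side of such a cell
over $\omega$. The light cells containing a given point are nested, and so
are the light complements. Hence the points $i$-close to a given point at
$\omega$ have measure at most $2\beta_i$. Call an edge $xy$ of $E_1$
\emph{exceptional} if, for some $i$,
\[
 \lambda\{\omega:x,y\text{ are $i$-close at }\omega\}>\beta_i^{1/2}
 \quad\text{or}\quad
 |\langle s_l\phi_i(x),\phi_i(y)\rangle|>M^2\sqrt{\sigma W_i}
 \ \text{ for some }l.
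\]
For each $x$ we have
$\Ex_y\langle s_l\phi_i(x),\phi_i(y)\rangle^2\le\|\Sigma\|W_i\le\sigma W_i$.
By Markov's inequality, the exceptional neighbors of any vertex have
measure $O(M^{-3})$. So every vertex lies on at most $D/M^2$ exceptional
edges.

A \emph{rectangle} consists of $u\ne u'$ in $U$ and $v\ne v'$ in $V$ such
that $uv,uv',u'v,u'v'$ are nonexceptional edges of $E_1$ and the
cross-ratio $\gamma$ of \eqref{eq:gamma} lies in $\Gamma$. Given a
rectangle, let $Z_i$ be the set of $\omega$ at which one of its four edges
is $i$-close. Then $\lambda(Z_i)\le4\beta_i^{1/2}$, and every crossing
cell that is not $i$-balanced lies over $Z_i$. By Lemma \ref{lem:cells},
\eqref{eq:auerbach}, and Cauchy--Schwarz for $\xi$, these cells have
measure at most
\begin{equation}\label{eq:error}
 \int_{Z_i}|\ell|\le\lambda(Z_i)\|\gamma\|+O\bigl(\lambda(Z_i)^{1/2}\bigr)
 \ll\beta_i^{1/4}(\|\gamma\|+1).
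\end{equation}
Since $\|\gamma\|\le\int_\Omega|\ell|$, the case $i=1$ gives
$\|\gamma\|+1\le2W_1$. The right side of \eqref{eq:error} for $i=2$ is
therefore $O(\beta_1^{25}W_1)$. By Lemma \ref{lem:cells}(c), every
rectangle satisfies
\begin{equation}\label{eq:key}
 \langle\phi(u)-\phi(v),\ \phi(u')-\phi(v')\rangle\le\eps.
\end{equation}
Next, $\sum_wn_ws_l(w)\log|\gamma|_w=\int_\Omega s_l\ell$. This differs
from $\langle s_l(\phi_i(u)-\phi_i(u')),\phi_i(v)-\phi_i(v')\rangle$ by at
most \eqref{eq:error}. Use the second part of \eqref{eq:auerbach} and
$M\beta_i^{1/4}\le M^{-3/2}$ to obtain
\begin{equation}\label{eq:height}
 \|\gamma\|\le8M^3\sqrt{\sigma W_i}+1/M\qquad(i=1,2).
\end{equation}

\smallskip\noindent\emph{Step 3: a reduction.}
We shall construct $E_0\subseteq E_1$, independently of the coloring, with
$|E_0|\ge D^2M^{-O(1)}$ and with all nonzero degrees on one side
$\gg\rho^4D$. It will satisfy the following statement, and also the
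statement with $U$ and $V$ exchanged, by the same proof.
\begin{quote}
$(*)$ Fix a coloring of rank at most $M$. Let $E''\subseteq E_0$ be a
nonempty set of nonexceptional edges, and let $U''$ be its set of
endpoints in $U$. If $|E''|\ge|U''|^2Y^{-1/4}$, then $E''$ has at least
$|E''|Y^{-1/2}$ fibers.
\end{quote}
This suffices. The degree conditions show that at least half the edges of
$E_0$, and at least half those of any $E'$ as in (ii), are nonexceptional.
Applying $(*)$ to these edges gives (i) and (ii), respectively.

If $(*)$ fails, cut each fiber of $E''$ into disjoint \emph{blocks} of
exactly $z=\lfloor\sqrt Y/2\rfloor$ edges, and discard the remainders. At
least half the edges survive, so the number $n_0$ of blocks satisfies
\begin{equation}\label{eq:blocks}
 n_0z^2\ge|U''|^2Y^{1/4}/8.
\end{equation}
We view a block as a subset of $U$ attached to a vertex of $V$. Let
$F(u,u')$ be the set of $v$ having a block that contains $u$ and $u'$. If
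$u\ne u'$, then any two distinct members of $F(u,u')$ form a rectangle
with $u,u'$, because the scalars in the coloring cancel from $\gamma$.

\smallskip\noindent\emph{Step 4: the case $\sigma\ge M\eps$.}
Let $C_1$ be a large absolute constant and $j=\lceil(8C_1Q)^4\rceil$. Let
$\Pi$ be the projection onto the eigenspaces of $\Sigma$ with eigenvalues
greater than $\sigma/\sqrt j$. It has rank at most $j$. Put
\[
 \phi'=\Pi\phi,\quad \phi''=\phi-\phi',\quad
 R=\frac{\sqrt j}{\sigma}(1-\Pi)\Sigma,\quad
 \sigma_0^2=\tr\bigl((1-\Pi)\Sigma^2\bigr).
\]
Then $\|R\|\le1$ and $\tr R^2\le j$. Define
\[
 \psi=\langle R\phi'',\phi''\rangle,\qquad f=\|\phi'\|^2+\psi,\qquad
 g(x,y)=\|\phi'(x)-\phi'(y)\|^2+\psi(x)+\psi(y).
\]
We have $f\le W_2$ and $g(x,y)\le2f(x)+2f(y)$. The mean of $f$ satisfies
\[
 \bar f=\tr(\Pi\Sigma)+\frac{\sqrt j\,\sigma_0^2}{\sigma}
 \ge\frac{\sigma^2-\sigma_0^2+\sqrt j\,\sigma_0^2}{\sigma}.
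\]
So $\bar f$ is at least both $\sigma$ and $\sqrt j\sigma_0^2/\sigma$, and
hence at least $j^{1/4}\sigma_0$. By \eqref{eq:poincare} and the bound on
neighborhoods, $\int_{E_1}g\ge\bar f/(2Q)$. Keep the edges for which
\begin{equation}\label{eq:kept}
 g(x,y)\ge C_1\bigl(|\langle\phi''(x),\phi''(y)\rangle|+\eps\bigr).
\end{equation}
The others contribute at most $C_1(\sigma_0+\eps)\le\bar f/(4Q)$ to
$\int_{E_1}g$. If $d(x)$ is the measure of the kept neighborhood of $x$,
it follows that $\Ex(fd)\ge\bar f/(16Q)$. The vertices with
$d(x)\ge1/(32Q)$ therefore have measure at least
$\bar f/(32QW_2)\ge M^{-O(1)}$. Choose a side containing at least half of
them, and let $E_0$ be the kept edges at those on that side.

Let $c\le1$ be as in Lemma \ref{lem:pair}. Call distinct vertices $x,x'$
\emph{linked} if
\[
 \|\phi'(x)-\phi'(x')\|\le\frac{\eps}{\sqrt{W_2}},\qquad
 |\psi(x)-\psi(x')|\le\eps,\qquad
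 \langle\phi''(x),\phi''(x')\rangle\ge c\min(\psi(x),\psi(x'))-2\eps.
\]
For some $n=M^{O(j)}$, any $n$ vertices include a linked pair. Indeed,
$W_2/\eps\le M^{O(1)}$, so $X$ splits into $M^{O(j)}$ classes on each of
which the first condition holds and $\theta\le\psi<\theta+\eps$ for some
$\theta\in\{0,\eps,2\eps,\dots\}$. In a class with $\theta>0$, apply Lemma
\ref{lem:pair}. In a class with $\theta=0$, any set of more than
$1+W_2/\eps$ vertices contains two with
$\langle\phi''(x),\phi''(x')\rangle\ge-\eps$, since the sum of their
vectors has nonnegative squared norm.

Suppose that $(*)$ fails. By averaging over its $n$-element subsets, each
block contains at least $z^2/n^2$ linked pairs. By \eqref{eq:blocks}, some
linked pair $u,u'$ has $|F(u,u')|\ge n$. Choose a linked pair $v,v'$ in
$F(u,u')$. On this rectangle the four values of $g$ agree up to $O(\eps)$.
Expand the left side of \eqref{eq:key} into its $\phi'$ and $\phi''$
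parts, and apply \eqref{eq:kept} to $uv'$ and $u'v$. The result is at
least
\[
 \|\phi'(u)-\phi'(v)\|^2+c\psi(u)+c\psi(v)-\frac{2g(u,v)}{C_1}-O(\eps)
 \ge\Bigl(c-\frac2{C_1}\Bigr)g(u,v)-O(\eps),
\]
with implied constants independent of $C_1$. As $g(u,v)\ge C_1\eps$, this
contradicts \eqref{eq:key} when $C_1$ is large.

\smallskip\noindent\emph{Step 5: the case $\sigma<M\eps$.}
Keep the edges with $|\langle\phi(x),\phi(y)\rangle|\le M^2\eps$. The
other pairs have measure at most $M^{-2}$, whereas
$\int_{E_1}1\ge1/(4Q)$. So the vertices of $U$ whose kept neighborhood has
measure at least $1/(32Q)$ themselves have measure at least $1/(32Q)$. Let
$E_0$ be the kept edges at these vertices.

Suppose that $(*)$ fails. Choose a uniformly random block $G$, with its
vertex $v$, and choose $u,u'\in G$ uniformly and independently. Given
$(u,u')$, the vertex $v$ is uniform on $F=F(u,u')$. Let $v'$ be a
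conditionally independent uniform member of $F$. By \eqref{eq:blocks}, the
probability that $u=u'$ or $v=v'$ is at most
$1/z+|U''|^2/(n_0z^2)\le\beta_2^{20}$. In all other cases we have a
rectangle, and \eqref{eq:key} gives
$\langle\phi(u),\phi(u')\rangle+\langle\phi(v),\phi(v')\rangle\le3M^2\eps$.

Choose $i$ with $\eps=\beta_i^{20}W_i$, and write $\beta=\beta_i$ and
$W=W_i$. Let $\nu_G,\nu_F$ be the uniform measures on $G,F$. Taking
expectations, we obtain
\begin{equation}\label{eq:disc}
 \int_{i\text{-balanced}}
 \Ex\bigl[(\nu_G(B)-\nu(B))^2+(\nu_F(B)-\nu(B))^2\bigr]\,dm
 \le4M^2\eps\le\beta^{19}W.
\end{equation}
For disjoint sets $A,A'$ we have
\begin{equation}\label{eq:pattern}
\begin{aligned}
 \Pr(u,v\in A,\ u',v'\in A')
   &=\Ex\bigl[1_A(u)1_{A'}(u')\,\nu_F(A)\nu_F(A')\bigr],\\
 \Ex\bigl[1_A(u)1_{A'}(u')\bigr]&=\Ex\bigl[\nu_G(A)\nu_G(A')\bigr],
\end{aligned}
\end{equation}
and on the first event we have a rectangle. Take $A$ to be an $i$-balanced
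cell $B$ and $A'$ its complement. Then $B$ is a crossing cell of a
rectangle with probability at least
\[
 \beta^2/4-\Ex|\nu_G(B)-\nu(B)|-\Ex|\nu_F(B)-\nu(B)|.
\]
On the other hand, \eqref{eq:height} gives $\|\gamma\|\le\beta^9W+1/M$,
and the crossing cells of a rectangle have measure at most
$\|\gamma\|+O(1)$. Integrating over $B$ and using \eqref{eq:disc},
\[
 \beta^2(W-1)/4-2\beta^9W\le\beta^9W+O(1).
\]
Hence $W\ll\beta^{-2}$. So every rectangle has $\|\gamma\|\le2/M$, and the
integral in \eqref{eq:disc} is at most $1/M$. By averaging, there is an
infinite place $w$ whose contribution to \eqref{eq:disc} is at most
$3n_w/M$ and for which
\begin{equation}\label{eq:local}
 \Ex\bigl[\,\bigl|\log|\gamma|_w\bigr|\,1_{\mathrm{rectangle}}\bigr]\le3/M.
\end{equation}

Embed $X$ in $\C$ through $w$. Put $L=1000$, and choose an absolute
$c_0\in(0,1/2]$ such that a disc of radius $L^4$ is covered by at most
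$1/(2c_0)$ discs of radius $1/2$. Take a smallest closed disc of
$\nu$-measure at least $c_0$. Its radius is positive. After a translation
and dilation, which change neither $\gamma$ nor the measure on cells, it
is the unit disc. By minimality, $\nu\{|x|\le L^4\}\le1/2$.

For $r=1$ and for $r=L^3$, the cells over $\Omega_w$ with
\[
 X\cap\{|x|\le r\}\subseteq B\subseteq\{|x|\le Lr\}
\]
have measure $\gg n_w$; to see this, consider the square containing $0$ at
the levels $Lr/8\le e^s\le Lr/4$. All these cells satisfy
$c_0\le\nu(B)\le1/2$, so they are $i$-balanced. Put $A=\{|x|\le L\}$ and
$A'=\{|x|>L^3\}$. A probability measure giving less than $c_0/2$ to $A$ or
to $A'$ differs from $\nu$ by at least $c_0/2$ on every cell in one of
these two families. So, with probability $1-O(1/M)$, both $\nu_G$ and
$\nu_F$ give at least $c_0/2$ to both $A$ and $A'$. By
\eqref{eq:pattern}, the event $u,v\in A$, $u',v'\in A'$ has probability
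$\gg1$. On this event
\[
 |\gamma|_w\ge\frac{|u'||v'|/4}{2L(|u'|+|v'|)}\ge\frac{L^2}{16}.
\]
This contradicts \eqref{eq:local}, and proves $(*)$ in the second case.
\end{proof}

\section{Radial ratios and singular values}\label{sec:radial}

In this section and the next, $\Phi$ is a nondegenerate bilinear form on
$k^2$, and a \emph{line} is a line through the origin. The set
$P\subset k^2\setminus\{0\}$ has $N$ points and occupies $D$ lines, each
containing between $h$ and $2h$ points. Thus $Dh\le N\le2Dh$.

Write $\Phi(p,q)=\det(p,Jq)$ with $J$ invertible. In a basis in which no
$p$ or $Jq$ has second coordinate zero, this becomes
\[
 \Phi(p,q)=a_pb_q(u_p-v_q),\qquad a_p,b_q\in k^\times,
\]
where $u_p$ and $v_q$ are the slopes of $p$ and $Jq$, and
$a_{\lambda p}=\lambda a_p$, $b_{\lambda q}=\lambda b_q$. The slopes form
sets $U,V$ of size $D$.

By a \emph{pair} we mean $(p,q)\in P^2$ with nonzero \emph{value}
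$\Phi(p,q)$. It \emph{projects} to the edge $(u_p,v_q)$. The sizes of its
two projection fibers are
\[
 \mu_1(p,q)=|\{p'\in P:\Phi(p',q)=\Phi(p,q)\}|,\qquad
 \mu_2(p,q)=|\{q'\in P:\Phi(p,q')=\Phi(p,q)\}|.
\]
The points counted by $\mu_1$ lie on distinct lines. Every statement below
has a \emph{transpose}, obtained by applying it to $\Phi(q,p)$. The letter
$T$ denotes a finite subset of $k^\times$, and groups are subgroups of
$k^\times$. Throughout, $0<\eta\le1/20$. A point $p$ is
\emph{$(\Gamma,\eta)$-rich} if $|P\cap\Gamma p|\ge\eta^2h$. Each line
contains at most $2\eta^{-2}$ rich $\Gamma$-orbits.

\begin{lemma}\label{lem:cosets}
There is an absolute $C_2$ such that the following holds. Let
$M\ge\max(\rank\Gamma,1/\eta)$ and $Y=M^{\eta^{-C_2}}$.
\begin{enumerate}
\item[(a)] At most $\eta N^2$ pairs have a value $\tau\in T$ with
$|T\cap\tau\Gamma|>Y|T|/D$.
\item[(b)] At most $\eta N^2$ pairs $(p,q)$ have $p$ a
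$(\Gamma,\eta)$-rich point and $\mu_1(p,q)>Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
The values in (a) lie in fewer than $D/Y$ cosets. Choose a random point on
each line for the first argument, and independently for the second. If (a)
fails, some choice gives a graph with at least $\eta D^2/4$ edges and
fewer than $D/Y$ colors, hence fewer than $D^2/Y$ fibers. For large $C_2$
this contradicts Theorem \ref{thm:arith}(i), applied with a fixed power of
$M$.

Suppose that (b) fails. Keeping one random rich orbit on each line that
has one, we can retain at least $\eta^3N^2/2$ of the pairs in question.
Classify them by $q$ and by their value. There are at most $N^2/Y$
classes. Delete those with fewer than $\eta^3Y/4$ retained pairs. The
remaining pairs project to at least $\eta^3D^2/16$ edges. Color these
edges using $\Gamma$, taking $a_u=a_p$ for a point $p$ in the chosen
orbit. Every fiber then has at least $\eta^3Y/4$ edges. This again
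contradicts Theorem \ref{thm:arith}(i).
\end{proof}

Let $P'\subseteq P$, and let $h(p)$ be the number of points of $P'$ on the
line of $p$. Let $E\subseteq P'\times P$ be a set of pairs with values in
$T$, and put
\[
 H(p,\tau)=|\{q:(p,q)\in E,\ \Phi(p,q)=\tau\}|
 \qquad(p\in P',\ \tau\in T).
\]
A \emph{bundle} consists of the pairs of $E$ with a given $q$ and with $p$
on a given line. A \emph{triple} is a tuple $(p,\tilde p,q)$ such that
$(p,q)$ and $(\tilde p,q)$ lie in one bundle; we allow $p=\tilde p$. It
has weight $1/h(p)$ and ratio $p/\tilde p\in k^\times$. Let $\wt(\Gamma)$
be the total weight of the triples with ratio in $\Gamma$.

\begin{lemma}[Rank from singular values]\label{lem:rank}
Suppose that each value is attained by at most $\Delta$ pairs of $E$, and
that each coset of a group $\Gamma_0$ contains at most $b$ elements of
$T$. Let $0<a\le b$ and $\eps>0$. There is a group $\Gamma$ with
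\[
 \wt(\Gamma)\ge\wt(\Gamma_0)-2\eps\Delta|T|-\eps N|P'|-aDN
\]
such that, for an absolute $C$ and every integer $n\ge1$,
\[
 \rank\Gamma\le\bigl(C\eps^{-3}\log^2(2b/a)\bigr)^n\,
 \tr\Bigl[\Bigl(\frac{H^*H}{N\Delta}\Bigr)^n\Bigr].
\]
\end{lemma}
\begin{proof}
Form a graph on $T$. If $1\ne p/\tilde p\in\Gamma_0$, the two triples
$(p,\tilde p,q)$ and $(\tilde p,p,q)$ together give one edge of weight
$1/h(p)$, joining $\Phi(p,q)$ to $\Phi(\tilde p,q)$. Weighted degrees are
at most $\Delta$. Start with the partition into cosets of $\Gamma_0$, and
perform the following operations until none has any effect.
\begin{enumerate}
\item Make a splitting step.
\item Delete the edges in a part that is not large.
\item If the number $n(p,\tilde p)$ of surviving triples $(p,\tilde p,q)$
is less than $\eps N$, delete their edges.
\end{enumerate}
By Lemma \ref{lem:split}, the first operation removes triples of total
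weight at most $2\eps\Delta|T|$. The values in a bundle are distinct, so
the second removes weight at most $a$ from each of at most $DN$ bundles.
The third removes weight at most $\eps N|P'|$. Let $\Gamma$ be generated
by the ratios of the surviving triples. The bound on $\wt(\Gamma)$
follows.

For a homomorphism $f:k^\times\to\R$, define $\tilde f:T\to\R$ by
subtracting from $f$ its mean on each large part, and setting $\tilde f=0$
on the other parts. On every surviving triple,
\begin{equation}\label{eq:increment}
 \tilde f(\Phi(p,q))-\tilde f(\Phi(\tilde p,q))=f(p/\tilde p).
\end{equation}
So $\tilde f$ determines $f$ on $\Gamma$. Every homomorphism
$\Gamma\to\R$ extends to $k^\times$, so the functions $\tilde f$ form a
space of dimension at least $\rank\Gamma$.

Define a matrix $\tilde H$, with rows indexed by $(p,\tilde p)$ and
columns by $T$. Its entry at $\tau$ is $h(p)^{-1/2}$ times the number of
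surviving triples $(p,\tilde p,q)$ with $\Phi(p,q)=\tau$. The right side
of \eqref{eq:increment} does not depend on $q$, so
\[
 \tilde H\tilde f(p,\tilde p)-\tilde H\tilde f(\tilde p,p)
 =h(p)^{-1/2}\,n(p,\tilde p)\,f(p/\tilde p).
\]
Square and sum. By the third operation and \eqref{eq:cheeger},
\[
 4\|\tilde H\tilde f\|^2
 \ge\eps N\sum_{p,\tilde p}\frac{n(p,\tilde p)}{h(p)}f(p/\tilde p)^2
 \gg\frac{\eps^3N\Delta}{\log^2(2b/a)}\|\tilde f\|^2.
\]
Hence $\tilde H^*\tilde H$ has at least $\rank\Gamma$ eigenvalues that are
$\gg\eps^3N\Delta/\log^2(2b/a)$. Finally,
$0\le\tilde H^*\tilde H\le H^*H$ entrywise, so
$\tr[(\tilde H^*\tilde H)^n]\le\tr[(H^*H)^n]$.
\end{proof}

\begin{proposition}[A rank bound independent of $N$]\label{prop:crude}
Let $K\ge1$ and $|T|\le KN$. There is a group $\Gamma$ of rank at most
$(K/\eta)^{O(1)}$ with the following property. Among the pairs $(p,q)$
with value in $T$ and $\mu_2(p,q)\le K$, all but at most $\eta N^2$ have
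$p$ a $(\Gamma,\eta)$-rich point.
\end{proposition}
\begin{proof}
Let $E$ be this set of pairs and $P'=P$. We may take $\Delta=KN$, and then
$\tr H^*H\le KN^2=N\Delta$. Let $R(\eps)$ be $2$ plus the least rank of a
group $\Gamma$ with $\wt(\Gamma)\ge\wt(k^\times)-\eps N^2$. Always
$R(\eps)\le N+2$.

Let $\eps\le1/20$, and let $\Gamma_0$ attain $R(\eps)$. Apply Lemma
\ref{lem:cosets}(a) with $\eps$ in place of $\eta$ and $M=R(\eps)/\eps$.
Remove from $T$ the cosets of $\Gamma_0$ containing more than $b=2YKh$ of
its elements. This deletes at most $\eps N^2$ pairs, and hence triples of
weight at most $2\eps N^2$. Now apply Lemma \ref{lem:rank} with $n=1$,
$a=\eps h$, and parameter $\eps/K^2$. The further loss of weight is at
most $4\eps N^2$. Therefore
\[
 R(7\eps)\le(K/\eps)^{O(1)}\log^2R(\eps)
 \le(K/\eps)^{O(1)}R(\eps)^{1/2}.
\]
Since $R$ is bounded, iteration gives
$\log R(\eps)\ll\sum_{i\ge1}2^{-i}\log(7^iK/\eps)\ll\log(K/\eps)$.

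Let $\Gamma$ attain $R(\eta^2/16)$. Bundles with fewer than $\eta h/2$
pairs contain at most $\eta N^2/2$ pairs in all. In any other bundle, a
point $p$ that is not rich has at least $\eta h/4$ partners outside
$\Gamma p$. Its pair thus contributes at least $\eta/8$ to
$\wt(k^\times)-\wt(\Gamma)$. There are at most $\eta N^2/2$ such pairs.
\end{proof}

\section{Projection fibers for comparable occupancies}\label{sec:fibers}

Suppose that the projection fibers have size about $\mu$. Proposition
\ref{prop:crude} gives a group of rank $\mu^{O(1)}$, but a contradiction
from Theorem \ref{thm:arith} requires the rank to be a small power of
$\mu$. We achieve this on a subset of $P$. The tool is a version of the
relation between traces and small-set expansion found by Arora, Barak, and
Steurer \cite{ABS}; see also \cite{OW}.

\begin{lemma}[A subgraph with small trace]\label{lem:trace}
Let $\nu$ be a measure of full support and mass at most $3$ on a finite
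set, and let $K\ge3$. Let $A$ be an operator on $L^2(\nu)$ with symmetric
kernel $0\le A(x,y)\le K$, vanishing on the diagonal, such that $A1\le1$.
Let $L\ge2$ be an integer with $K^{-L^{-L}}\le\min(\|A\|,1/2)$. Then there
are $0<\lambda<1$, an integer $1\le n\le L^L$, and a nonempty set $S$ such
that
\[
 \lambda^{-n}\le K^{2/L},\qquad A1_S\ge\lambda^2/4\ \text{ on }S,\qquad
 \tr A_S^{2n}\le49K^{3/L},
\]
where $A_S$ is the restriction of $A$ to $S\times S$.
\end{lemma}
\begin{proof}
For $0\le i\le L$, put $\lambda_i=K^{-L^{-i}}$, and let $\pi_i$ be the
least measure of a set $S$ with $\|A_S\|\ge\lambda_i$. Since
$\|A_S\|\le K\nu(S)$, we have $\pi_0\ge K^{-2}$. Also $\pi_L\le K$. Choose
$i\ge1$ with $\pi_i\le K^{3/L}\pi_{i-1}$, and put $\pi=\pi_{i-1}$,
$\lambda=\lambda_i$, and $n=L^{i-1}+1$. The first inequality holds.

The operator $A$ is a contraction on $L^1$ and $L^2$. Any $f\ge0$ with
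$\|f\|_1\le1$ is the sum of $f_1=f1_{f>2/\pi}$, whose support has measure
less than $\pi/2$, and a function of $L^2$ norm at most $\sqrt{2/\pi}$.
Split $Af_1$ in the same way. On the union of the two supports, $A$ has
norm less than $\lambda_{i-1}$. Hence
\[
 \|Af\|_2\le\lambda_{i-1}\|f\|_2+3\pi^{-1/2}.
\]
Iterate this $n-1$ times, starting from $f=A(x,\cdot)$, which has
$\|f\|_2\le\sqrt K$. Every row of the kernel of $A^n$ then has $L^2$ norm
at most $K^{-1/2}+6\pi^{-1/2}\le7\pi^{-1/2}$. Since the kernel is
nonnegative, $\tr A_S^{2n}\le49\nu(S)/\pi$ for every $S$.

Let $S_0$ attain $\pi_i$. It remains to find a nonempty $S\subseteq S_0$
with $A1_S\ge\lambda^2/4$ on $S$. If there is none, order $S_0$ so that
$\int_{y>x}A(x,y)\,d\nu(y)<\lambda^2/4$ for each $x$. By the Schur test,
each triangular half of $A_{S_0}$ has norm less than $\lambda/2$. This
contradicts $\|A_{S_0}\|\ge\lambda$.
\end{proof}

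\begin{proposition}\label{prop:fine}
For every $\theta\ge1$ there is $\mu_0$ such that the following holds. If
$\mu\ge\mu_0$ and $|T|\le\mu N$, then fewer than $N^2/4$ pairs have value
in $T$ and satisfy $\mu\le\mu_1,\mu_2\le\mu^\theta$.
\end{proposition}
\begin{proof}
Suppose otherwise. In this proof implied constants may depend on $\theta$,
and $\mu$ is large.

\smallskip\noindent\emph{Step 1: preparation.}
Apply Proposition \ref{prop:crude} and its transpose with $\eta=1/20$. Let
$\Gamma_0$ be the product of the two groups, and apply Lemma
\ref{lem:cosets}(a) to it. After shrinking $T$, every coset of $\Gamma_0$
contains at most $b=h\mu^{O(1)}$ elements of $T$, where $b\ge h$, and at
least $N^2/10$ of our pairs remain with both points rich. Keep one random
rich orbit on each line for the first argument, and independently for the
second. We obtain a set $E$ of $\gg N^2$ pairs in which proportional first
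points have ratio in $\Gamma_0$, and likewise for second points.

The edges onto which $\gg h^2$ pairs of $E$ project form a graph of
density at least some absolute $\rho>0$. Apply Theorem
\ref{thm:arith}(ii) to it, with $M$ chosen so that $Y=\mu^{1/4}$. Thus $M$
is a fixed positive power of $\mu$. Our situation is symmetric under
transposition, so we may assume that $U$ and $V$ are not exchanged. Let
$\bar E_0$ be the resulting graph, and let $E_0$ be the pairs of $E$
projecting into it. Let $P_0$ be the set of $p\in P$ for which $u_p$ has
nonzero degree in $\bar E_0$. Then
\[
 |P_0|\gg N\mu^{-1/4},\qquad |E_0|\gg N|P_0|.
\]

Let $n_\tau$ be the number of pairs in $E_0$ with value $\tau$, and let
$m_\tau$ be the number of second points in these pairs. Since
$\mu_1\ge\mu$, we have $\sum_\tau m_\tau\le N^2/\mu$. Discard the values
with $n_\tau<\mu^{1/2}m_\tau$ or $n_\tau<|E_0|/(4|T|)$. At least half of
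$E_0$ remains, and the remaining values satisfy
$|P_0|/\mu\ll n_\tau\le\mu^\theta|P_0|$. Dyadic pigeonholing gives
$T_1\subseteq T$ and $\Delta\gg|P_0|/\mu$ with
\begin{equation}\label{eq:regular}
 \Delta/2<n_\tau\le\Delta,\quad m_\tau\le\Delta\mu^{-1/2}
 \quad(\tau\in T_1),\qquad
 \sum_{\tau\in T_1}n_\tau\gg\frac{N|P_0|}{\log\mu}.
\end{equation}

\smallskip\noindent\emph{Step 2: a subset with small trace.}
Let $H$ be the matrix of $E_0$ on $P_0\times T_1$. On $P_0\sqcup T_1$
define
\[
 \nu(p)=\frac1{|P_0|},\qquad \nu(\tau)=\frac{\Delta}{N|P_0|},\qquad
 A(p,\tau)=A(\tau,p)=\frac{|P_0|H(p,\tau)}{\Delta},
\]
with all other entries zero. The mass of $\nu$ is at most $3$, we have
$A1\le1$, and the kernel is at most $K=\mu^{\theta+2}$. Testing on
constants gives $\|A\|\gg1/\log\mu$. The nonzero eigenvalues of $A$ are
the nonzero singular values of $H/\sqrt{N\Delta}$ and their negatives, and
the same holds for restrictions.

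Choose $L$, depending only on $\theta$, with $K^{30/L}\le M$. Lemma
\ref{lem:trace} gives $\lambda$, $n$, and $S=P'\sqcup T'$. Put
$\kappa=\lambda^2/4$, so that $\kappa^2/16\ge1/M$. Let $E'$ be the pairs
of $E_0$ with first point in $P'$ and value in $T'$. Each $p\in P'$ is the
first point of at least $\kappa N$ of them, and each $\tau\in T'$ is the
value of at least $\kappa\Delta$. Hence
\begin{equation}\label{eq:dense}
 |E'|\ge\kappa\max(N|P'|,\ \Delta|T'|),\qquad
 |P'|\ge\kappa\Delta\mu^{-\theta}\ge N\mu^{-O(1)}.
\end{equation}

\smallskip\noindent\emph{Step 3: the contradiction.}
Consider the triples of $E'\subseteq P'\times P$. All their ratios lie in
$\Gamma_0$. Cauchy--Schwarz over the bundles gives
$\wt(\Gamma_0)\ge|E'|^2/(N|P'|)\ge\kappa|E'|$. Apply Lemma
\ref{lem:rank} to $E'$ and $T'$ with
\[
 \eps=\kappa^2/10,\qquad a=\kappa|E'|/(5DN).
\]
By \eqref{eq:dense}, $h\mu^{-O(1)}\le a\le h$. We obtain a group $\Gamma$
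with $\wt(\Gamma)\ge\kappa|E'|/2$ and
\[
 \rank\Gamma\ll\lambda^{-12n}(\log\mu)^{2n}K^{3/L}
 \le K^{27/L}(\log\mu)^{2L^L}.
\]
Thus $\rank\Gamma\le M$.

On each line keep a $\Gamma$-orbit carrying the most pairs of $E'$. An
orbit contributes to $\wt(\Gamma)$ at most its number of pairs times its
proportion of the points of $P'$ on that line. So at least
$\wt(\Gamma)\ge\kappa|E'|/2$ pairs are kept. Classify them by their second
point and value. By \eqref{eq:regular} there are at most
$\Delta|T'|\mu^{-1/2}$ classes. Repeatedly delete the pairs at any first
point with fewer than $\kappa^2N/8$ pairs, and any class with fewer than
$\kappa^2\mu^{1/2}/8$ pairs. By \eqref{eq:dense}, this removes at most
$\kappa|E'|/4$ pairs.

The remaining pairs project to a nonempty subgraph of $\bar E_0$. Its
nonzero degrees on $U$ are at least $\kappa^2D/16\ge D/M$. Color it using
$\Gamma$, taking $a_u=a_p$ for a point $p$ in the kept orbit. Every fiber
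has at least $\kappa^2\mu^{1/2}/8\ge2\mu^{1/2}/M>Y$ edges. This
contradicts Theorem \ref{thm:arith}(ii).
\end{proof}

\begin{proposition}[Comparable occupancies]\label{prop:single}
Suppose that $D\ge1000$, and let $\delta N^2$ be the number of pairs whose
(nonzero) value is outside $T$.
\begin{enumerate}
\item[(a)] If $\delta\le10^{-3}$, then $|T|\ge c_*N$, where
$c_*\in(0,1]$ is absolute.
\item[(b)] If $K\ge1$ and $|T|\le KN$, there is a group $\Gamma$ of rank
at most $(K/\eta)^{\eta^{-O(1)}}$ for which all but $O(\delta+\eta)N$
points are $(\Gamma,\eta)$-rich.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume $\delta\le10^{-3}$, since otherwise (b) is trivial. With one
argument fixed, $\Phi$ vanishes at no more than $2h\le N/500$ points. Call
$\mu\ge1$ \emph{admissible} if at least $N^2/2$ pairs have value in $T$
and $\min(\mu_1,\mu_2)\le\mu$.

We claim that if $\mu$ is admissible and $|T|\le\mu N$, then some group of
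rank at most $(\mu/\eta)^{\eta^{-O(1)}}$ makes all but $6(\delta+2\eta)N$
points rich. After transposing if necessary, at least $N^2/4$ pairs have
value in $T$ and $\mu_2\le\mu$. Proposition \ref{prop:crude} gives a group
$\Gamma_1$ of rank at most $(\mu/\eta)^{O(1)}$ with at least $N/5$ rich
points. Consider all pairs whose first point is $(\Gamma_1,\eta)$-rich.
Every $q$ is the second point of at least $N/6$ of them. By Lemma
\ref{lem:cosets}(b), all but $(\delta+\eta)N^2$ of them have value in $T$
and $\mu_1\le Y$, where $\mu\le Y\le(\mu/\eta)^{\eta^{-O(1)}}$. Apply the
transpose of Proposition \ref{prop:crude} with $K=Y$. For the resulting
group, at most $(\delta+2\eta)N^2$ of these pairs have a second point that
is not rich. This proves the claim.

Now let $\mu$ be the least admissible integer. At least $0.49N^2$ pairs
have value in $T$ and $\min(\mu_1,\mu_2)\ge\mu$. Suppose that $\mu\ge2$
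and $|T|\le\mu N$. Use the claim with $\eta=10^{-3}$, followed by Lemma
\ref{lem:cosets}(b) and its transpose. For an absolute $\theta$, all but
$0.04N^2$ pairs satisfy $\mu_1,\mu_2\le\mu^\theta$. Proposition
\ref{prop:fine} then bounds $\mu$. Thus, for an absolute $\mu_0\ge2$,
\[
 \mu\le\max(\mu_0,\ |T|/N).
\]
At most $2\mu N|T|$ pairs have value in $T$ and $\min(\mu_1,\mu_2)\le\mu$.
So $|T|\ge N/(4\mu)$, which gives (a). For (b), apply the claim to the
admissible number $\mu_0K$.
\end{proof}

\section{Proof of the dot-product bound}\label{sec:proof}

Let $k,\Phi,P$ be as in Theorem \ref{thm:main}. Consider the $\Q$-algebra
generated by the coordinates of the points and the coefficients of $\Phi$.
Invert $\det\Phi$, one nonzero value of $\Phi$, and one nonzero coordinate
of each difference of distinct points. By the Nullstellensatz, this
algebra has a homomorphism to $\overline{\Q}$. That homomorphism preserves
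$|P|$ and the hypotheses, and does not increase the number of values. So
we may assume that $k$ is a number field. Delete the origin, put $N=|P|$,
and let $t$ be the number of nonzero values.

Let $h_{\max}$ be the largest number of points on a line. Some $q\in P$
has $\Phi(\cdot,q)$ nonzero on a fullest line: this follows from
nondegeneracy if two lines are occupied, and from the hypothesis
otherwise. Hence $t\ge h_{\max}$.

Let $P_j$ consist of the points on lines whose occupancy lies in
$[2^j,2^{j+1})$, and put $N_j=|P_j|$. Let $I_*$ be the set of $j$ for
which $P_j$ occupies at least $1000$ lines. The other $P_j$ contain at
most $4000h_{\max}$ points in all. Selecting a single $j$ would lose a
logarithm. We show instead that distant scales use essentially different
values.

Give each pair in $P_j\times P_j$ the weight $1/N_j$. For $I\subseteq I_*$
put $N_I=\sum_{j\in I}N_j$. Let $F_I(T)$ be the total weight of the pairs
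in $\bigcup_{j\in I}P_j\times P_j$ whose nonzero value is outside $T$.

\begin{lemma}[Summing over occupancies]\label{lem:scales}
There are absolute constants $0<\alpha\le1/4$ and $C\ge1$, and an absolute
integer $J_0\ge2$, such that the following holds with $J_i=J_0^{2^i}$. If
$I\subseteq I_*$, $|I|\le J_i$, and $T\subset k^\times$ is finite, then
\[
 C|T|+J_i^\alpha F_I(T)\ge c_iN_I,\qquad\text{where}\quad
 c_i=1-\sum_{l=1}^iJ_l^{-\alpha/3}\ge\frac12.
\]
\end{lemma}
\begin{proof}
We choose $\alpha$ small, then $J_0$ large, and put $C=J_0/c_*$. By
Proposition \ref{prop:single}(a), $N_j\le|T|/c_*+1000F_{\{j\}}(T)$ for
each $j\in I_*$. Summing proves the case $i=0$.

Let $i\ge1$, $J=J_i$, and $\eta=J^{-\alpha}$. We may assume $|T|\le N_I$.
The indices with $N_j<N_I/J^2$ carry total weight at most $N_I/J$. Each
other index has $|T|\le J^2N_j$, and Proposition \ref{prop:single}(b)
supplies a group for it. Let $\Gamma$ be the product of these groups. Then
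$\log(2+\rank\Gamma)\le\eta^{-O(1)}\log J$.

Fix one of these other indices $j$. Suppose that $p$ is
$(\Gamma,\eta)$-rich in $P_j$, and that the coset $\Phi(p,q)\Gamma$
contains fewer than $\eta^22^{j-1}$ elements of $T$. Then more than half
the pairs in $(P_j\cap\Gamma p)\times\{q\}$ have value outside $T$. So
such pairs $(p,q)$ have total weight at most $2F_{\{j\}}(T)$. Combine this
with Proposition \ref{prop:single}(b) and Lemma \ref{lem:cosets}(a), and
sum over $j$. Apart from total weight $O(F_I(T)+\eta N_I)$, every pair in
$P_j\times P_j$, $j\in I$, has a value $\tau\in T$ with
\[
 \eta^22^{j-1}\le|T\cap\tau\Gamma|\le YJ^22^{j+1},\qquad
 \log Y\le\eta^{-O(1)}\log J.
\]
Put $j(\tau)=\log_2|T\cap\tau\Gamma|$. For small $\alpha$ and large $J_0$,
these inequalities imply $|j(\tau)-j|\le J^{1/4}$.

Partition $\R$ into half-open intervals of length $\sqrt J=J_{i-1}$, with
a uniformly random shift. Two numbers within $J^{1/4}$ of each other are
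separated with probability at most $J^{-1/4}\le\eta$. For each interval
$Z$ put $T_Z=\{\tau\in T:j(\tau)\in Z\}$. For some shift,
\[
 \sum_ZF_{I\cap Z}(T_Z)\ll F_I(T)+\eta N_I.
\]
The sets $T_Z$ are disjoint, and $|I\cap Z|\le J_{i-1}$. Summing the
induction hypothesis over $Z$ gives
\[
 c_{i-1}N_I\le C|T|+O\bigl(J^{\alpha/2}F_I(T)+J^{-\alpha/2}N_I\bigr)
 \le C|T|+J^\alpha F_I(T)+J^{-\alpha/3}N_I.
\]
The last step holds for large $J_0$, because the implied constant does not
depend on $J_0$ or $C$.
\end{proof}

Apply Lemma \ref{lem:scales} with $I=I_*$, with $i$ large enough, and with
$T$ the set of all nonzero values. Then $F_I(T)=0$, so
\[
 N\le N_{I_*}+4000h_{\max}\le(2C+4000)\,t.
\]
This proves Theorem \ref{thm:main}.\qed

\subsection{Distinct pairs}

For $|P|\ge2$, the theorem remains true if only pairs with $p\ne q$ are
counted. Let $T$ be the set of their nonzero values. Then
$|T|\ge h_{\max}-1$ and $F_{I_*}(T)\le|I_*|\le1+\log_2N$. Take the least
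$i$ with $J_i\ge|I_*|$. Lemma \ref{lem:scales} gives
$N\ll|T|+\log^2(2N)$. This proves the assertion for large $N$, and it is
trivial for bounded $N$.

\begin{thebibliography}{99}

\bibitem{ABS} S. Arora, B. Barak, and D. Steurer, \emph{Subexponential
algorithms for Unique Games and related problems}, Proc. 51st IEEE
Symposium on Foundations of Computer Science (2010), 563--572.

\bibitem{GK} L. Guth and N. H. Katz, \emph{On the Erd\H{o}s distinct
distances problem in the plane}, Ann. of Math. (2) \textbf{181} (2015),
155--190.

\bibitem{HRS} B. Hanson, O. Roche-Newton, and S. Senger, \emph{Convexity,
superquadratic growth, and dot products}, J. Lond. Math. Soc. (2)
\textbf{107} (2023).

\bibitem{IRR} A. Iosevich, O. Roche-Newton, and M. Rudnev, \emph{On
discrete values of bilinear forms}, Sb. Math. \textbf{209} (2018),
1482--1497; arXiv:1512.02670.

\bibitem{Kok} Kokkinos, the bound $N^{2/3+7/1425}$ for distinct dot
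products, as cited in \cite{Lu1,Lu2}.

\bibitem{Lu1} Z. Lu, \emph{A dot-product bound from separate
growth-minimizing bases}, arXiv:2609.06730.

\bibitem{Lu2} Z. Lu, \emph{Distinct dot products and the multiplicative
rank of directions}, arXiv:2612.19107.

\bibitem{OW} R. O'Donnell and D. Witmer, \emph{Markov chain methods for
small-set expansion}, arXiv:1204.4688.

\bibitem{OAI} OpenAI, \emph{The weak pinned planar distance theorem},
preprint, 23 September 2026, \url{https://github.com/openai/math}.

\bibitem{RS} M. Rudnev and S. Stevens, \emph{An update on the sum-product
problem}, Math. Proc. Cambridge Philos. Soc. \textbf{173} (2022).

\end{thebibliography}
\end{document}
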